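\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\AR}{\operatorname{AR}}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\dv}{\underline{\dim}\,}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\title[Maranda's Functor and Auslander's Conjecture]{Maranda's Functor and Auslander's Conjecture on Grothendieck Groups}
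\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a complete Cohen--Macaulay local ring and let $\Lambda$ be an $R$-order. By work of Butler, Auslander and Reiten, if $\Lambda$ has finite Cohen--Macaulay type then the almost split sequences generate the relations of its Grothendieck group. Auslander conjectured the converse. We prove this conjecture in every dimension, with no restriction on the characteristic or the residue field.

The main step is to show that the Auslander--Reiten quiver of an isolated singularity of infinite Cohen--Macaulay type carries infinitely many linearly independent additive functions. The proof applies Maranda's reduction modulo a system of parameters to direct limits along rays of irreducible maps, and combines the resulting chain condition with its dual.
\end{abstract}

\maketitle

\section{Introduction}

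Let $R$ be a complete Cohen--Macaulay local ring, let $\Lambda$ be an $R$-order and let $\CC$ be the category of maximal Cohen--Macaulay $\Lambda$-modules. Write $K^{\oplus}(\Lambda)$ for the free abelian group on the indecomposable modules in $\CC$. The elements $[L]-[M]+[N]$ coming from exact sequences $0\to L\to M\to N\to 0$ in $\CC$ generate a subgroup $\Ex(\Lambda)$, and $K^{\oplus}(\Lambda)/\Ex(\Lambda)$ is the Grothendieck group of $\Lambda$. Those coming from almost split sequences generate a subgroup $\AR(\Lambda)$. Results of Butler \cite{But} and of Auslander and Reiten \cite{AR} say that $\AR(\Lambda)=\Ex(\Lambda)$ when $\Lambda$ has \textbf{finite type}, that is, when $\CC$ has only finitely many indecomposables.

Auslander \cite{Aus84} proved the converse for Artin algebras, and the assertion that it holds in general is known as Auslander's conjecture. It was proved for one-dimensional complete domains by Auslander and Reiten \cite{AR}, for commutative Gorenstein isolated singularities by Hiramatsu \cite{Hi}, and for isolated singularities which are Gorenstein orders or have finite global dimension by Enomoto \cite{En}. For general isolated singularities, the best result we know of is that of Kobayashi \cite{Ko} and Enomoto \cite{En}: if $\AR(\Lambda)=\Ex(\Lambda)$ then only finitely many indecomposables occur in syzygies of modules in $\CC$. That conclusion is weaker than finite type, as hereditary algebras already show. In section \ref{S-Groth} we prove the conjecture.

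\medskip
\noindent
{\bfseries Theorem \ref{main}.} \textit{For an order $\Lambda$ over a complete Cohen--Macaulay local ring, the following are equivalent.
\begin{enumerate}
\item $\Lambda$ has finite type.
\item $\AR(\Lambda)=\Ex(\Lambda)$.
\item $\Ex(\Lambda)/\AR(\Lambda)$ is a torsion group.
\end{enumerate}}
\medskip

Taking $\Lambda=R$ gives the conjecture for commutative rings. We deduce the theorem from a statement about the Auslander--Reiten quiver alone.

\medskip
\noindent
{\bfseries Theorem \ref{infiniterank}.} \textit{If $\Lambda$ is an isolated singularity of infinite type then $K^{\oplus}(\Lambda)/\AR(\Lambda)$ has infinite rank.}
\medskip

For finite-dimensional algebras over perfect fields this follows from the existence of infinitely many Auslander--Reiten components, shown by Chang and Tang \cite{CT}. Our proof does not use the second Brauer--Thrall theorem.

Part of the argument has a parallel in Gregory's paper \cite{Gr} on orders over discrete valuation domains. Her idea is that Maranda's functor, reduction modulo a power of the uniformiser, remains useful beyond finitely generated modules. In particular, she studies the direct limit up a generalised tube of lattices through its completion and through its reductions, which are $\Sigma$-pure-injective by a theorem of Krause \cite{Kr}. She also combines the duality for lattices with the duality available over Artin algebras. In sections \ref{S-Mar} and \ref{S-cyl} we take analogous steps, adapting her use of $\Sigma$-pure-injectivity to arbitrary dimension and to \emph{cylinders}, which are parts of the quiver that look like a tube far from its mouth. Rays give a descending chain condition, duality gives an ascending one, and together with Maranda's lifting lemma they yield the following.

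\medskip
\noindent
{\bfseries Theorem \ref{cylthm}.} \textit{Let $\Lambda$ be an isolated singularity. If finitely many cylinders contain almost all indecomposables in $\CC$ then $\Lambda$ has finite type.}
\medskip

This is in the spirit of the theorem of Herzog \cite{He} and Krause \cite{Kr} that no Artin algebra has Krull--Gabriel dimension one.

Section \ref{S-add} shows that the hypothesis of \ref{cylthm} holds whenever $K^{\oplus}(\Lambda)/\AR(\Lambda)$ has finite rank. The combinatorics there is modelled on the descriptions of periodic, stable and semi-stable components by Happel, Preiser and Ringel \cite{HPR}, Zhang \cite{Zh} and Liu \cite{Liu}. We prove the statements we need directly, since our setting differs from theirs.

Two conventions should be kept in mind. ``Almost all'' means all but finitely many up to isomorphism. A function on modules is called \emph{additive} if it is additive on direct sums and on almost split sequences; it need not be additive on other exact sequences.

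\section{Preliminaries}\label{S-prelim}

Throughout, $(R,\mm)$ is a complete Cohen--Macaulay local ring of dimension $d\geq 0$ with canonical module $\omega$. We write $\ell$ for length over $R$ and $D$ for Matlis duality. An \textbf{$R$-order} is a module-finite $R$-algebra $\Lambda$ which is maximal Cohen--Macaulay over $R$. The category $\CC$ consists of the finitely generated right $\Lambda$-modules which are maximal Cohen--Macaulay over $R$, and $\ind\CC$ is its set of isomorphism types of indecomposables. We call $\Lambda$ an \textbf{isolated singularity} if $M_\pp$ is projective over $\Lambda_\pp$ for all $M\in\CC$ and all primes $\pp\neq\mm$. This condition is left-right symmetric.

We recall some standard facts from \cite{Aus78,Aus86,AB}; see \cite{Yo} for the commutative case. The category $\CC$ is Krull--Schmidt, and $(-)^\dagger:=\Hom_R(-,\omega)$ is an exact duality with the corresponding category for $\Lambda^{op}$. There are enough injectives in $\CC$, and they are the modules in $\add\omega_\Lambda$, where $\omega_\Lambda:=\Hom_R(\Lambda,\omega)$. Every finitely generated module is a quotient of a module in $\CC$ by a submodule $Y$ with $\Ext^{>0}(\CC,Y)=0$. Hence $\CC$ has weak kernels and, by duality, weak cokernels.

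\emph{Until section \ref{S-Groth}, $\Lambda$ is an isolated singularity.} Each $X\in\ind\CC$ then has a minimal right almost split map $\theta X\to X$ and a minimal left almost split map $X\to\theta^-X$. If $X$ is not projective then there is an almost split sequence
\[\eta_X:\quad 0\to\tau X\to\theta X\to X\to 0,\]
and $D\underline{\Hom}(X,-)\cong\Ext^1(-,\tau X)$ on $\CC$. We extend $\tau$ additively, with value $0$ on projectives.

For $X,Y\in\ind\CC$, put $e_X:=\ell(\End X/\rad\End X)$ and $\irr(X,Y):=\ell(\rad(X,Y)/\rad^2(X,Y))$. The Auslander--Reiten quiver has an arrow $X\to Y$ when $\irr(X,Y)\neq0$. The multiplicity of $X$ in $\theta Y$ is $\irr(X,Y)/e_X$, and that of $Y$ in $\theta^-X$ is $\irr(X,Y)/e_Y$. If $X$ is not projective then $e_{\tau X}=e_X$ and $\irr(\tau X,Y)=\irr(Y,X)$.

Call an indecomposable \textbf{exceptional} if it is projective, injective, or joined by an arrow to a projective or injective. There are only finitely many of these. The formulas above give
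\begin{equation}\label{equivariant}
\theta^-\tau^{-1}X\cong\tau^{-1}\theta^-X\quad\text{whenever $\tau^{-1}X$ is defined and not exceptional.}
\end{equation}

The next lemma is a special case of Auslander's defect formula.

\begin{lemma}\label{defect}
Let $0\to L\to M\to N\to0$ be exact in $\CC$ and let $X\in\CC$. If every map $L\to\tau X$ extends to $M$ then every map $X\to N$ lifts to $M$.
\end{lemma}
\begin{proof}
We may assume that $X$ is indecomposable and not projective. If some map $X\to N$ does not lift then the pullback $0\to L\to E\to X\to0$ does not split. So $\eta_X$ is its pushout along a map $L\to\tau X$. This map extends to $M$, hence to $E$, and so $\eta_X$ splits, a contradiction.
\end{proof}

Let $\FF=\FF(\Lambda)$ be the category of finitely presented covariant $R$-linear functors from $\CC$ to $R$-modules all of whose values have finite length. As $\CC$ has weak cokernels, $\FF$ is closed under kernels, cokernels, extensions and finitely generated subfunctors. Unless we say otherwise, subfunctors and quotients are taken in $\FF$.

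The simple functors $S^X:=\Hom(X,-)/\rad(X,-)$, for $X\in\ind\CC$, belong to $\FF$. A functor in $\FF$ has finite length if and only if it vanishes on almost all indecomposables. We write $\langle w\rangle$ for the subfunctor of $G$ generated by $w\in G(X)$.

\begin{lemma}\label{functors}
Let $G\in\FF$.
\begin{enumerate}
\item If $\Hom(Z_2,-)\to\Hom(Z_1,-)\to\Hom(Z_0,-)\to G\to0$ is exact and $X$ is not a summand of $Z_0\oplus Z_1\oplus Z_2$ then $G(\eta_X)$ is exact. So $G$ is exact on almost all almost split sequences.
\item For each $A\in\CC$, $G$ has a finite filtration each of whose factors is simple or vanishes on $A$.
\item The assignment $G\mapsto DG((-)^\dagger)$ is an exact duality between $\FF(\Lambda)$ and $\FF(\Lambda^{op})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $G_0:=G$ and let $G_1,G_2$ be the first two syzygies. The sequences $\Hom(Z_i,\eta_X)$ are exact. So each $G_i(\theta X)\to G_i(X)$ is surjective. By dimension shifting, the cokernels of these three maps are the three homology modules of $G(\eta_X)$.

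(2) If $X$ is an indecomposable summand of $A$ and $0\neq w\in G(X)$ then $\langle w\rangle$ has quotient $S^X$. Apply induction on $\ell G(A)$ to the kernel of $\langle w\rangle\to S^X$ and to $G/\langle w\rangle$.

(3) By symmetry it suffices to show that the contravariant functor $DG$ is finitely presented. By (2) we may assume that $G$ is simple or that $G(\Lambda)=0$. In the first case a right almost split map gives a presentation. In the second, $G$ is the cokernel of a map $\underline{\Hom}(Z_1,-)\to\underline{\Hom}(Z_0,-)$. So $DG$ is the kernel of a map $\Ext^1(-,\tau Z_0)\to\Ext^1(-,\tau Z_1)$. These two functors are finitely presented because $\CC$ has enough injectives.
\end{proof}

By duality, the last assertion of (1) also holds for finitely presented contravariant functors with values of finite length.

Suppose $B\in\CC$ has $\Lambda$ as a summand. Write $\Hom_B(X,Y)$ for $\Hom(X,Y)$ modulo the maps which factor through $\add B$. It has finite length and, since $\add B$-approximations exist on both sides, it is finitely presented as a functor of either variable.

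\begin{lemma}\label{quotient}
Let $\Sigma\subseteq\ind\CC$ be a finite set containing no summand of $B$, and let $T$ be its direct sum. Put $G:=\Hom_B(T,-)$, viewed as a functor to modules over the Artin algebra $H:=\Hom_B(T,T)$.
\begin{enumerate}
\item If $0\to L\to M\to N\to0$ is exact in $\CC$ and every map $B\to N$ lifts to $M$ then $GL\to GM\to GN$ is exact.
\item If $G(\tau T)=0$ then $G(\theta X)\cong\rad_H GX$ for all $X\in\Sigma$, and there is no oriented cycle of arrows within $\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose the composite of $f:T\to M$ with $M\to N$ factors through $B'\in\add B$. Lift $B'\to N$ to $M$ and subtract the resulting map $T\to B'\to M$ from $f$. The difference factors through $L$.

(2) By (1) applied to $\eta_X$, the map $G(\theta X)\to GX$ is injective. Its image is the image of $\rad(T,X)$, which is $\rad_HGX$. As $GX\neq0$, an arrow $X'\to X$ within $\Sigma$ forces $\ell GX'<\ell GX$.
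\end{proof}

\section{Maranda's functor and direct limits}\label{S-Mar}

Fix an ideal $\qq$ of $R$ generated by a system of parameters. Following \cite{Gr}, we use the name \textbf{Maranda's functor} for
\[U:M\mapsto M/M\qq.\]
It is exact on $\CC$ and belongs to $\FF$. So $r(M):=\ell(M/M\qq)$ is additive on all exact sequences in $\CC$, and $r(M)\geq1$ if $M\neq0$.

The lifting lemma below is Maranda's argument, as in \cite[Chapter 6]{Yo} and \cite[section 3]{Gr}. We let the parameters depend on the domain of the map, so no uniform annihilator of $\Ext^1$ is needed.

\begin{lemma}\label{maranda}
For each $Z\in\CC$ there is a system of parameters $y_1,\ldots,y_d$ with the following property. For all $W\in\CC$, every map $Z\to W/W(y_1^2,\ldots,y_d^2)$ agrees modulo $(y_1,\ldots,y_d)$ with a map $Z\to W$.
\end{lemma}
\begin{proof}
Choose the $y_i$ to annihilate $\underline{\End}\,Z$, and hence $\Ext^1(Z,-)$. Put $W_i:=W/W(y_1^2,\ldots,y_i^2)$ and let $g:Z\to W_i$ with $i\geq1$. Since $y_i$ is regular on $W_{i-1}$, the obstruction to lifting $g$ to $W_{i-1}$ is a class $\xi\in\Ext^1(Z,W_{i-1})$. The obstruction to lifting the induced map $Z\to W_{i-1}/W_{i-1}y_i$ is $y_i\xi=0$. So $g$ agrees modulo $y_i$ with a map $Z\to W_{i-1}$. Now use descending induction on $i$.
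\end{proof}

We apply this to the completion of a direct limit; compare \cite[section 4]{Gr}.

\begin{theorem}\label{limit}
Let $N$ be the direct limit of a sequence $X_0\to X_1\to\cdots$ of pairwise non-isomorphic indecomposables in $\CC$. If $N/N\qq$ has finite length then it is zero.
\end{theorem}
\begin{proof}
Suppose that it is non-zero, and let $Z:=\varprojlim N/N\qq^k$. Since $\qq$ is finitely generated, $Z/Z\qq^k\cong N/N\qq^k$ for all $k$. Since $R$ is complete, $Z$ is finitely generated. The natural map
\[(M/M\qq)\otimes_{R/\qq}\qq^k/\qq^{k+1}\to M\qq^k/M\qq^{k+1}\]
is bijective for $M=X_n$, hence for $M=N$, hence for $M=Z$. So the multiplicity of $\qq$ on $Z$ equals $\ell(Z/Z\qq)$, and therefore $Z\in\CC$.

Take $y_1,\ldots,y_d$ as in \ref{maranda} and put $I:=(y_1^2,\ldots,y_d^2)$. As $I$ contains a power of $\qq$, we have $Z/ZI\cong\varinjlim X_n/X_nI$. So the projection $Z\to Z/ZI$ factors through some $X_n/X_nI$. By \ref{maranda}, there is a map $Z\to X_n$ whose composite with $X_n\to N\to Z$ is the identity modulo $\mm$. This composite is surjective, so it is an automorphism, and it factors through $X_m$ for all $m\geq n$. Thus $Z\cong X_m$ for all $m\geq n$, a contradiction.
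\end{proof}

\section{Cylinders and duality}\label{S-cyl}

\begin{definition}
Let $a,b>0$ and $h_0$ be integers, and call $h(i,j):=bi-aj$ the \textbf{height} of $(i,j)\in\Z^2$. A \textbf{cylinder} of period $(a,b)$ is a family of modules $X(i,j)\in\ind\CC$, indexed by the points of height at least $h_0$, such that
\begin{enumerate}
\item $X(i,j)=X(i',j')$ if and only if $(i'-i,j'-j)\in\Z(a,b)$, and
\item whenever $h(i,j+1)\geq h_0$ there is an almost split sequence
\[0\to X(i,j)\to X(i+1,j)\oplus X(i,j+1)\to X(i+1,j+1)\to0.\]
\end{enumerate}
\end{definition}

A cylinder has finitely many modules of each height. Arrows along a \textbf{row} ($j$ fixed) raise the height, and arrows along a \textbf{column} ($i$ fixed) lower it. The modules $X(-j,-i)^\dagger$ form a cylinder over $\Lambda^{op}$. For an arrow $X\to Y$ at large height, both multiplicities equal one, so $e_X=\irr(X,Y)=e_Y$. Hence $e_X$ is bounded on a cylinder.

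The two middle terms in (2) are not isomorphic. So any pair of irreducible maps from $X(i,j)$ to them is minimal left almost split, and its cokernel completes the pair to a commutative square. Repeating this, any choice of irreducible maps along the two sides leaving the initial corner of a rectangle of indices extends to a commutative grid of almost split squares. Dually, we may prescribe the two sides entering the final corner. We call this \textbf{filling} the rectangle. The maps in the grid are not required to be periodic.

Let $G\in\FF$. By \ref{functors}, there is $h_G\geq h_0$ such that $G$ is exact on the sequence in (2) whenever $h(i,j+1)\geq h_G$. At heights at least $h_G$, the difference $\ell GX(i+1,j)-\ell GX(i,j)$ is therefore independent of $j$ and has period $a$ in $i$. So
\[\ell GX(i+a,j)-\ell GX(i,j)\]
is a constant there, necessarily a non-negative integer. We call it the \textbf{slope} of $G$ on the cylinder.

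\begin{lemma}\label{kercoker}
For each cylinder and each $G\in\FF$ there is a constant $\kappa$ with the following property. Let $f$ be a composite of irreducible maps at heights at least $h_G$. If $f$ runs along a row then $\ell(\ker Gf)\leq\kappa$. If $f$ runs along a column then $\ell(\operatorname{coker}Gf)\leq\kappa$.
\end{lemma}
\begin{proof}
Let $\kappa$ be the maximum of $\ell GX(i,j)$ over the heights in $[h_G,h_G+a+b)$. Consider a filled rectangle $[i,i']\times[j,j']$ whose lowest corner $(i,j')$ has height in this interval. The functor $G$ takes each small square, and hence the whole rectangle, to a square which is both a pullback and a pushout. So parallel sides have isomorphic kernels and isomorphic cokernels. Thus the kernel along row $j$ embeds in $GX(i,j')$, and the cokernel along column $i'$ is a quotient of $GX(i,j')$. In the first case of the lemma, choose such a rectangle with $f$ along row $j$. In the second, choose one with $f$ along column $i'$.
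\end{proof}

\emph{For the rest of this section, suppose that finitely many given cylinders contain almost all indecomposables.} The same is then true for $\Lambda^{op}$.

Let $\alpha(G)$ be the sum of the slopes of $G$ on these cylinders. We call $G$ \textbf{bounded} if $\ell G$ is bounded on $\ind\CC$, or equivalently if $\alpha(G)=0$.

In each cylinder, fix irreducible maps along each of the rows $j=0,\ldots,b-1$. We call these finitely many direct systems the \textbf{rays}. Every module in a cylinder lies on a ray. For a ray with direct limit $N$, put $G(N):=\varinjlim_iGX(i,j)$; in particular $U(N)=N/N\qq$. Let $\rho(G)$ be the sum, possibly infinite, of $\ell G(N)$ over all rays. Both $\alpha$ and $\rho$ add along short exact sequences in $\FF$.

\begin{lemma}\label{rays}
If $G\in\FF$ has infinite length then $\rho(G)>0$. Moreover, $G$ has a subquotient $S$ with a chain $S=S_0\supset S_1\supset\cdots$ such that $S_n/S_{n+1}\cong S^{X(i+n,j)}$ for all $n$, for some point $(i,j)$ of one of the cylinders.
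\end{lemma}
\begin{proof}
Let $A$ be the sum of the finitely many indecomposables which lie in no cylinder or have height less than $h_0+a$ in some cylinder. By \ref{functors}(2), we may replace $G$ by a subquotient and assume $GA=0$.

Since $G$ is finitely generated, there is a cylinder and an element $w\in GX(i,j)$ such that $\langle w\rangle$ has infinite length. Within this cylinder, choose $w$ with $h(i,j)$ minimal and with $0\leq j<b$. Since $GA=0$, there is an irreducible map $v:X(i,j)\to X(i,j+1)$. By minimality, $\langle vw\rangle$ has finite length. So $S:=\langle w\rangle/\langle vw\rangle$ has infinite length.

Let $w_n\in SX(i+n,j)$ be the image of $w$ along the ray, and put $S_n:=\langle w_n\rangle$. Fill the strip between rows $j$ and $j+1$, starting from the ray and $v$. By commutativity, the map $X(i+n,j)\to X(i+n,j+1)$ kills $w_n$. Together with the next map of the ray it is left almost split. So $S_{n+1}$ is the image of $\rad(X(i+n,j),-)$ in $S_n$, and $S_n/S_{n+1}$ has length at most one.

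As $S$ has infinite length, every $w_n$ is non-zero. Hence $S_n/S_{n+1}\cong S^{X(i+n,j)}$ by Nakayama's lemma, and $\rho(G)\geq\rho(S)>0$.
\end{proof}

The next result is the central one. It replaces the descending chain condition which \cite[section 4]{Gr} obtains from \cite{Kr} for the reductions of the direct limit up a generalised tube. We need a different proof because the maps in a cylinder have not been chosen periodically.

\begin{proposition}\label{dcc}
Let $G\in\FF$.
\begin{enumerate}
\item There is a finite upper bound for $\rho(Q)$ as $Q$ ranges over the bounded quotients of $G$.
\item There is $G'\subseteq G$ such that $G/G'$ is bounded and every bounded quotient of $G'$ has finite length.
\item There is a bounded $G''\subseteq G$ such that every bounded subfunctor of $G/G''$ has finite length.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Consider the ray along row $j$ of a cylinder, with direct limit $N$, and let $\kappa$ be the constant for $G$ in \ref{kercoker}. We show that $\ell Q(N)\leq\kappa$. Let $m$ bound $\ell Q$ on $\ind\CC$ and let $h(i,j)\geq h_G$. Fill the rectangle $[i,i+ma]\times[j-mb,j]$, using the maps of the ray along row $j$. Two of its sides give maps
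\[X(i,j-mb)\xrightarrow{\ f\ }X(i,j)\xrightarrow{\ g\ }X(i+ma,j).\]
By commutativity, $gf$ is also the composite along a path through the points $(i+ka,j-mb+kb)$ for $0\leq k\leq m$. All these points carry the same module $W$. So $gf\in(\rad\End W)^m$, and $Q(gf)=0$ because $\ell QW\leq m$.

Thus the image of $Qg$ is a quotient of $\operatorname{coker}Qf$, which is a quotient of $\operatorname{coker}Gf$. So the image of $QX(i,j)$ in $Q(N)$ has length at most $\kappa$. This holds for all large $i$, and hence $\ell Q(N)\leq\kappa$.

(2) Choose $G'$ with $G/G'$ bounded and $\rho(G/G')$ maximal. A bounded quotient $Q$ of $G'$ then has $\rho(Q)=0$, so it has finite length by \ref{rays}.

(3) Apply (2) over $\Lambda^{op}$ and use the duality of \ref{functors}(3), which preserves boundedness and finite length.
\end{proof}

\begin{lemma}\label{simplebounded}
Suppose that every subfunctor of $S\in\FF$ has finite length or finite colength. Then $S$ is bounded.
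\end{lemma}
\begin{proof}
We may assume that $S$ has infinite length. A subquotient of infinite length inherits the hypothesis and agrees with $S$ on almost all indecomposables. So we may assume that $S$ has a chain $S=S_0\supset S_1\supset\cdots$ as in \ref{rays}. Let $S_\infty:=\bigcap_nS_n$, which need not lie in $\FF$. The functor $S/S_\infty$ has length $e_X$ at each $X=X(i+n,j)$ and vanishes on all other indecomposables. So its values on $\ind\CC$ have bounded length.

An element of $S_\infty$ generates a subfunctor of infinite colength, hence of finite length. Such an element is eventually sent to zero along any ray. Therefore $S(N)=(S/S_\infty)(N)$ has finite length for every ray. On the other hand, \ref{kercoker} gives $\ell S(N)\geq\ell SX-\kappa$ for all $X$ far along that ray. So $\ell S$ is bounded on each ray, and $S$ is bounded.
\end{proof}

\begin{theorem}\label{cylthm}
Let $\Lambda$ be an isolated singularity. If finitely many cylinders contain almost all indecomposables in $\CC$ then $\Lambda$ has finite type.
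\end{theorem}
\begin{proof}
We first show that every functor in $\FF$ is bounded. Otherwise choose $G$ with $\alpha(G)$ positive and minimal. Take $G'\subseteq G$ as in \ref{dcc}(2), apply \ref{dcc}(3) to $G'$ to get $G''\subseteq G'$, and put $S:=G'/G''$. Then $\alpha(S)=\alpha(G)$, and all bounded subfunctors and bounded quotients of $S$ have finite length. If $S'\subseteq S$ then, by minimality, one of $S'$ and $S/S'$ is bounded, and so has finite length. Now \ref{simplebounded} gives $\alpha(S)=0$, a contradiction.

In particular, Maranda's functor $U$ is bounded. So $U(N)$ has finite length for every ray, and $\rho(U)=0$ by \ref{limit}. By \ref{rays}, $U$ has finite length. Since $U$ vanishes on no indecomposable, $\ind\CC$ is finite.
\end{proof}

\section{Additive functions}\label{S-add}

We extend functions $f:\ind\CC\to\Q$ additively over direct sums. For non-projective $X\in\ind\CC$, put
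\[\partial f(X):=f(\tau X)-f(\theta X)+f(X).\]
We call $f$ \textbf{additive} if $\partial f=0$, and \textbf{almost additive} if $\partial f$ has finite support. The function $r$ is additive and, by \ref{functors}(1), $\ell G$ is almost additive for every $G\in\FF$. A \textbf{germ} is an almost additive function modulo functions of finite support.

The additive functions form the dual space of $\Q\otimes(K^\oplus(\Lambda)/\AR(\Lambda))$. So $K^\oplus(\Lambda)/\AR(\Lambda)$ has finite rank if and only if
\begin{equation}\tag{$*$}
\text{the space of additive functions is finite-dimensional.}
\end{equation}
By duality, $(*)$ holds for $\Lambda$ if and only if it holds for $\Lambda^{op}$.

\begin{lemma}\label{germs}
Assume $(*)$. Let $V$ be the space of finitely supported functions on $\ind\CC$, and $V'$ the space of those on the non-projective indecomposables. Then $V'/\partial V$ and the space of germs are finite-dimensional.
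\end{lemma}
\begin{proof}
Every linear form on $V'$ is $f\mapsto\sum_Xf(X)g(X)/e_X$ for a unique function $g$ on $\ind\CC$ vanishing on projectives. If $Y$ is not injective and $\delta_Y$ is its characteristic function then this form sends $\partial\delta_Y$ to
\[\frac1{e_Y}\Big(g(Y)-\sum_X\frac{\irr(Y,X)}{e_X}g(X)+g(\tau^{-1}Y)\Big)=\frac{\partial g(\tau^{-1}Y)}{e_Y}.\]
So the forms vanishing on $\partial V$ come from additive functions, and $V'/\partial V$ is finite-dimensional. The map from germs to $V'/\partial V$ induced by $\partial$ has kernel consisting of the germs of additive functions. This gives the second claim.
\end{proof}

\subsection{Tails}

We first exclude the parts of the quiver which resemble a preprojective component.

\begin{definition}
A subset $\Sigma\subseteq\ind\CC$ \textbf{starts a tail} if the modules $\tau^{-n}X$, for $X\in\Sigma$ and $n\geq0$, are defined, non-projective and pairwise non-isomorphic and, with $\Sigma_n:=\tau^{-n}\Sigma$, the following hold.
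\begin{enumerate}
\item For $X\in\Sigma$, the indecomposable summands of $\theta^-X$ lie in $\Sigma_0\cup\Sigma_1$, and $\theta^-\tau^{-n}X\cong\tau^{-n}\theta^-X$ for all $n\geq0$.
\item The full subquiver on $\Sigma$ has no oriented cycle, and it has a vertex $X_0$ to which there is a path within $\Sigma$ from every vertex of $\Sigma$.
\end{enumerate}
\end{definition}

We use the following facts about a connected hereditary Artin algebra $H$ with Coxeter transformation $c$. Such an algebra is finite-dimensional over its centre, which is a field.
\begin{itemize}
\item For indecomposable $M$, the vector $c\,\dv M$ is negative if $M$ is projective and equals $\dv\tau_HM$ otherwise. If $H$ has finite type then $c$ has finite order and fixes no non-zero vector. If $H$ is wild then $c$ fixes no positive vector. The functor $\tau_H$ is left exact and restricts to an exact self-equivalence of the category of regular modules. See \cite{DR} and \cite[Chapter VIII]{ARS}.
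\item If $H$ is tame then the regular indecomposables form pairwise orthogonal tubes, infinitely many of which are homogeneous \cite{DR,CB91}.
\item If $H$ is wild then, for some field $K$, there is a full exact embedding of the finite-dimensional $K\langle x,y\rangle$-modules into the finitely generated $H$-modules \cite{Ri}, \cite[section 8]{CB92}.
\end{itemize}

\begin{lemma}\label{bricks}
Let $H$ be a connected hereditary Artin algebra of infinite type, let $Y$ be a finitely generated $H$-module with no non-zero preprojective summand, and let $q\geq1$. There are modules $E_1,\ldots,E_q$ such that $\Hom_H(Y,E_i)=0$, $\Hom_H(E_j,E_i)=0$ for $j\neq i$, and, for each $i$, infinitely many indecomposables have a finite filtration with all factors $E_i$.
\end{lemma}
\begin{proof}
If $H$ is tame, take the quasi-simple modules of $q$ homogeneous tubes containing no summand of $Y$.

Suppose $H$ is wild. The images of $q$ distinct simple $K[x]$-modules have self-extensions, so they are regular. They satisfy every condition except possibly the one involving $Y$, and so do their images under $\tau_H^{-m}$. It remains to see that $\Hom_H(Y,\tau_H^{-m}E_i)=0$ for large $m$. This is Kerner's lemma \cite{Ke}, whose proof works over any field, as follows.

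We may assume $Y$ is regular. The image $I$ of a non-zero map $Y\to\tau_H^{-m}E_i$ is regular and $\tau_H^mI$ embeds in $E_i$. So $c^m\dv I\leq\dv E_i$. There are finitely many possibilities for $\dv I$. For each of them, the positive vectors $c^k\dv I$ are pairwise distinct, since otherwise their sum over a period would be fixed by $c$. So only finitely many $m$ occur.
\end{proof}

\begin{proposition}\label{notail}
If $(*)$ holds then no set starts a tail.
\end{proposition}
\begin{proof}
Suppose that $\Sigma$ starts a tail.

\medskip\noindent\emph{Case 1: $\Sigma$ is infinite.} By \ref{germs}, there is a finitely supported $f$ such that $\partial f$ is non-zero and supported on $\{\tau^{-n}X_0\mid n\geq1\}$. Then $f$ is non-zero on some $\Sigma_n$. Take the largest such $n$ and put $X:=\tau^{-n}X_0$. We may assume $f(X)\geq0$. For $Z\in\Sigma_n$ other than $X$, the equation $\partial f(\tau^{-1}Z)=0$ reads
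\[f(Z)=\sum_{Z'\in\Sigma_n}\frac{\irr(Z,Z')}{e_{Z'}}f(Z').\]
If $f$ took a negative value on $\Sigma_n$ then this would produce an infinite path within $\Sigma_n$ on which $f$ is negative. That is impossible, since $f$ has finite support and there are no oriented cycles. So $f\geq0$ on $\Sigma_n$. Following positive values in the same way shows that $f(X)>0$. The equation now gives $f(Z)>0$ for every $Z$ with a path to $X$ within $\Sigma_n$. These are all the elements of the infinite set $\Sigma_n$, a contradiction.

\medskip\noindent\emph{Case 2: $\Sigma$ is finite.} We construct arbitrarily many independent germs.

\emph{Step 1: a hereditary algebra.} Put $\mathcal T:=\bigcup_{n\geq0}\Sigma_n$. Let $B$ be the sum of $\Lambda$ and those indecomposable summands of the $\theta X$, $X\in\Sigma$, which are not in $\mathcal T$. For $X'\in\mathcal T$, every indecomposable summand of $\theta X'$ lies in $\mathcal T$ or in $\add B$. The quiver on $\mathcal T$ has no oriented cycles, and each vertex has finitely many predecessors in it. By induction on $X'$, therefore, $\Hom_B(X,X')=0$ for $X,X'\in\mathcal T$ unless there is a path from $X$ to $X'$ in $\mathcal T$.

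Put $A:=\omega_\Lambda\oplus\tau B$. By the contravariant form of \ref{functors}(1), there is $n\geq1$ such that $\Hom_B(-,A)$ is exact on $\eta_X$ for all $X\in\Sigma_m$ with $m>n$. Let $T$ be the direct sum of $\Sigma_n$ and put
\[G:=\Hom_B(T,-),\qquad H:=\Hom_B(T,T),\qquad Y:=GA.\]
By the previous paragraph, $G(\tau T)=0$. By \ref{quotient}(2), the radical of each indecomposable projective $H$-module $GX$, $X\in\Sigma_n$, is the projective module $G(\theta X)$. So $H$ is a connected hereditary Artin algebra, and its projectives have the same numbers $e_X$ and $\irr(X,X')$ as $\Sigma_n$.

Use the coordinates $\dv M=(\ell\Hom_H(GX,M))_{X\in\Sigma_n}$. If $\partial f$ vanishes on $\Sigma_{m+1}$ then the vector $f|_{\Sigma_{m+1}}$ is obtained from $f|_{\Sigma_m}$ by applying the simple reflections in an order compatible with the arrows. That is,
\begin{equation}\label{coxeter}
f|_{\Sigma_{m+1}}=c\,(f|_{\Sigma_m}).
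\end{equation}
If $H$ had finite type then $1+c+\cdots+c^{k-1}=0$, where $k$ is the order of $c$. This contradicts \eqref{coxeter} for the positive function $r$. So $H$ has infinite type.

\emph{Step 2: $Y$ has no non-zero preprojective summand.} The natural map $\Hom_B(X,A)\to\Hom_H(GX,Y)$ is bijective for $X\in\Sigma_n$. For $X\in\Sigma_m$ with $m>n$, the sequence
\[G(\tau X)\to G(\theta X)\to GX\to0\]
is exact, by \ref{quotient}(1) and because $X$ is not a summand of $T$. Apply $\Hom_H(-,Y)$ and compare with the exact sequence $\Hom_B(\eta_X,A)$. By induction along the quiver, the natural map is bijective for all these $X$, and so $\Hom_H(G(-),Y)$ is exact on $\eta_X$.

The same exactness holds for each indecomposable summand $Y'$ of $Y$. Applying \eqref{coxeter} to $\ell\Hom_H(G(-),Y')$ gives $c^k\dv Y'\geq0$ for all $k\geq0$. So $Y'$ is not preprojective.

\emph{Step 3: realising $H$-modules.} For an $H$-module $L$, let $\overline L$ be its quotient by the sum of the images of all maps $Y\to L$. Let $M$ be a finitely generated indecomposable $H$-module with $\Hom_H(Y,M)=0$. We claim that $M\cong\overline{GW_M}$ for some $W_M\in\ind\CC$.

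Choose $f:T'\to T''$ in $\add T$ with $\operatorname{coker}Gf\cong M$, and let $g:T'\to A'$ be a left $\add(A\oplus\tau T)$-approximation. Since $\omega_\Lambda$ is a summand of $A$, the map $g^\dagger$ is surjective. So $(f,g)$ gives an exact sequence
\[0\to T'\to T''\oplus A'\to C\to0\]
in $\CC$. Every map $T'\to\tau B\oplus\tau T$ extends to the middle term. By \ref{defect}, every map $B\oplus T\to C$ lifts to it. So \ref{quotient}(1) shows that $GT'\to GT''\oplus GA'\to GC\to0$ is exact, and hence so is
\[GA'\to GC\to M\to0.\]
Here $GA'\in\add Y$, because $G(\tau T)=0$. Thus $\overline{GC}\cong M$, and a suitable indecomposable summand of $C$ serves as $W_M$.

\emph{Step 4: independent germs.} Take $E_1,\ldots,E_q$ as in \ref{bricks}. The functors $F_i:=G(-)\otimes_HDE_i$ lie in $\FF$, and
\[\ell F_iW=\ell\Hom_H(GW,E_i)=\ell\Hom_H(\overline{GW},E_i).\]
As $M$ ranges over the indecomposables filtered by $E_j$, Step 3 gives infinitely many modules $W_M$. On each of them $F_j$ is non-zero and $F_i$ is zero for $i\neq j$. So the germs of $\ell F_1,\ldots,\ell F_q$ are linearly independent. As $q$ is arbitrary, this contradicts \ref{germs}.
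\end{proof}

\subsection{The shape of the quiver}

We treat periodic and non-periodic $\tau$-orbits separately.

\begin{lemma}\label{periodic}
If $(*)$ holds then finitely many cylinders contain almost all $\tau$-periodic indecomposables.
\end{lemma}
\begin{proof}
Form a locally finite graph on the periodic orbits, joining two orbits when there is an arrow between their members. By \eqref{equivariant}, if a periodic orbit has no exceptional member then all neighbours of its members are periodic. So a component of the graph involving no exceptional module is a union of components of the quiver, and the restriction of $r$ to it, extended by zero, is additive. By $(*)$, the graph has finitely many components.

Call an orbit $O$ \emph{bare} if it has no exceptional member and, for $X\in O$, the module $\theta^-X$ is the sum of two indecomposables lying in two different orbits other than $O$.

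Let $O_0,O_1,\ldots$ be a path of distinct orbits, and let $r_n$ be the average of $r$ on $O_n$. For $n\geq1$ and $X\in O_n$, the module $\theta^-X$ has a summand in $O_{n-1}$ and one in $O_{n+1}$. Averaging $r(X)+r(\tau^{-1}X)=r(\theta^-X)$ over a common period gives
\[(r_n-r_{n-1})-(r_{n+1}-r_n)\geq0.\]
If $O_n$ has no exceptional member and is not bare then there is a third summand, and the left side is at least $1$. The differences $r_{n+1}-r_n$ are non-increasing, so they are non-negative because all $r_n$ are positive. Hence almost all $O_n$ are bare.

It follows that almost all periodic orbits are bare. Otherwise, K\"onig's lemma applied to a rooted spanning tree of some component gives an infinite path with infinitely many non-bare orbits beyond each of its vertices. This path is eventually bare, and from then on nothing branches off it, a contradiction.

So almost all periodic orbits lie on one of finitely many infinite paths $O_0,O_1,\ldots$ of bare orbits. On such a path, a power of $\tau$ fixing $X$ fixes both summands of $\theta^-X$. So all $O_n$ have the same size $p$. Choose $Y_n\in O_n$ with arrows $Y_n\to Y_{n+1}$. Then $X(i,j):=\tau^{-j}Y_{i-j}$, for $i\geq j$, is a cylinder of period $(p,p)$ containing every $O_n$.
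\end{proof}

Call a non-periodic orbit \textbf{right infinite} if $\tau^{-n}X$ is defined for all its members $X$ and all $n\geq0$. Left infinite orbits are defined dually.

\begin{lemma}\label{nonperiodic}
If $(*)$ holds then there are only finitely many right infinite orbits. For $X$ in such an orbit, some cylinder contains $\tau^{-n}X$ for all large $n$.
\end{lemma}
\begin{proof}
Choose $X_O$ in each right infinite orbit $O$. By \eqref{equivariant}, there is a finite multiset $E(O)$ of pairs $(O',s)$, with $s\in\Z$, such that
\begin{equation}\label{edges}
\theta^-\tau^{-n}X_O\cong\bigoplus_{(O',s)\in E(O)}\tau^{-(n+s)}X_{O'}\quad\text{for all large }n.
\end{equation}
The orbits $O'$ here are right infinite; they are not periodic because a finite orbit has only finitely many neighbours. Regard $(O',s)$ as an edge from $O$ to $O'$ of \emph{shift} $s$. There is then also an edge from $O'$ to $O$ of shift $1-s$. Fix a connected component $\Gamma$ of the resulting graph.

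\emph{Some closed walk in $\Gamma$ of positive length has total shift at most $0$.} Suppose not, and fix $O_0\in\Gamma$. The total shifts of walks from $O$ to $O_0$ are then bounded below. Let $p(O)$ be their minimum, and replace each $X_O$ by $\tau^{-(m-p(O))}X_O$. Since only finitely many modules are exceptional, we can choose a single $m$ so large that all these modules are defined and no new $\tau^{-n}X_O$, $n\geq0$, is exceptional. Then \eqref{edges} holds for all $n\geq0$, with new shifts $s+p(O')-p(O)$.

The new shifts are non-negative, so they lie in $\{0,1\}$ because edges can be reversed. They vanish along walks attaining $p(O)$, and there is no cycle of edges of shift $0$. Thus $\{X_O\mid O\in\Gamma\}$ starts a tail, contradicting \ref{notail}.

Now choose a closed walk $O_0,O_1,\ldots,O_l=O_0$ of total shift $t\leq0$, with $l\geq1$ minimal. By minimality $O_0,\ldots,O_{l-1}$ are distinct. Extend the walk periodically over $\Z$ and let $t_k$ be the partial sums of its shifts, so that $t_0=0$ and $t_{k+l}=t_k+t$.

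Suppose $t=0$. For large $n$, the modules $\tau^{-(n+t_k)}X_{O_k}$, $0\leq k<l$, form an oriented cycle. They lie in distinct non-periodic orbits, so their sum $T$ has no summand in common with $B:=\Lambda\oplus\tau T$. This contradicts \ref{quotient}(2). Hence $t<0$. Put $(a,b):=(-t,l-t)$ and
\[X(i,j):=\tau^{-(i+t_{j-i})}X_{O_{j-i}}.\]
The number $i+t_{j-i}$ differs from $(bi-aj)/l$ by a bounded amount. So $X(i,j)$ is defined at large heights, and these modules include $\tau^{-n}X_{O_k}$ for all large $n$. They satisfy condition (1) for a cylinder. At large heights, $\tau^{-1}X(i,j)=X(i+1,j+1)$ and
\[\theta^-X(i,j)\cong X(i+1,j)\oplus X(i,j+1)\oplus Z(i,j),\]
where the vanishing of $Z(i,j)$ depends only on $j-i$ modulo $l$.

Put $\Delta(i,j):=r(X(i+1,j))-r(X(i,j))$. Additivity of $r$ gives
\[\Delta(i,j)=\Delta(i,j+1)-r(Z(i,j)).\]
If some $Z(i,j)$ is non-zero then $\Delta(i,j)\to-\infty$ as $j\to-\infty$, for every $i$. There are only $a$ columns modulo the period, so $\Delta(i,j)\to-\infty$ as $h(i,j)\to\infty$. Then $r$ becomes negative along a row, which is absurd. So all $Z(i,j)$ vanish. Hence the $X(i,j)$ form a cylinder and $\Gamma=\{O_0,\ldots,O_{l-1}\}$.

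Finally, the restriction of $r$ to a cylinder, extended by zero, is almost additive with infinite support. Different components $\Gamma$ give disjoint cylinders, hence independent germs. By \ref{germs}, there are only finitely many components.
\end{proof}

\begin{theorem}\label{infiniterank}
If $\Lambda$ is an isolated singularity of infinite type then $K^{\oplus}(\Lambda)/\AR(\Lambda)$ has infinite rank.
\end{theorem}
\begin{proof}
Suppose the rank is finite, so that $(*)$ holds for $\Lambda$ and $\Lambda^{op}$. An orbit which is not periodic, right infinite or left infinite is finite and contains a projective, so there are finitely many such orbits. Apply \ref{periodic} to $\Lambda$, and \ref{nonperiodic} to both $\Lambda$ and $\Lambda^{op}$. We find that finitely many cylinders contain almost all indecomposables. By \ref{cylthm}, $\Lambda$ has finite type.
\end{proof}

\section{Grothendieck groups}\label{S-Groth}

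In this section $\Lambda$ is an arbitrary $R$-order, and $\AR(\Lambda)$ is generated by whichever almost split sequences exist in $\CC$. We write $\Omega W$ for the kernel of a projective cover of $W$. The second half of the next proof recovers the result on syzygies from \cite{Ko} and \cite{En}; we include it in the form we need.

\begin{lemma}\label{syzygy}
If $\Ex(\Lambda)/\AR(\Lambda)$ is torsion then $\Lambda$ is an isolated singularity and $K^\oplus(\Lambda)/\Ex(\Lambda)$ is finitely generated.
\end{lemma}
\begin{proof}
Let $\pp\neq\mm$ be prime. The class of an almost split sequence is annihilated by $\mm$, so the sequence splits at $\pp$. Send $[M]$ to the class of the completion $\widehat{M_\pp}$ in the split Grothendieck group of finitely generated $\widehat{\Lambda_\pp}$-modules. That group is free by the Krull--Schmidt theorem. Our homomorphism kills $\AR(\Lambda)$, so it kills $\Ex(\Lambda)$. Applying this to $0\to\Omega W\to P\to W\to0$ shows that $\widehat{W_\pp}$, and hence $W_\pp$, is projective for all $W\in\CC$. So $\Lambda$ is an isolated singularity.

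Choose a surjection $Z\to\rad\Lambda$ with $Z\in\CC$ whose kernel $Y$ satisfies $\Ext^{>0}(\CC,Y)=0$. If $W\in\CC$ and $\Ext^1(W,Z)=0$ then $\Ext^1(W,\rad\Lambda)=0$. In that case every map from a summand of $W$ onto a simple module lifts to the projective cover of that simple module, so $W$ is projective.

Take an exact sequence $0\to Z\to I\to Z'\to0$ in $\CC$ with $I$ injective. A non-zero multiple of $[Z]-[I]+[Z']$ is an integer combination of the relations given by finitely many almost split sequences $\eta_{A_1},\ldots,\eta_{A_k}$.

Let $X$ be a non-projective indecomposable summand of $\Omega M$, where $M\in\CC$ has projective cover $P$. Then $W:=P/X$ is an extension of $M$ by a summand of $\Omega M$, so it lies in $\CC$. It is not projective, so $\Ext^1(W,Z)\neq0$. Since $\Ext^1(W,I)=0$, the function $\ell\Ext^1(W,-)$ does not vanish on $[Z]-[I]+[Z']$. Hence $\Ext^1(W,-)$ is not exact on some $\eta_{A_i}$. Applying \ref{functors}(1) to
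\[\Hom(W,-)\to\Hom(P,-)\to\Hom(X,-)\to\Ext^1(W,-)\to0,\]
we see that $A_i\cong X$ or $A_i$ is a summand of $W$. In the second case $\Omega A_i$ is a non-zero summand of $X$, so $X\cong\Omega A_i$.

Since $[M]=[P]-[\Omega M]$ modulo $\Ex(\Lambda)$, the Grothendieck group is generated by the indecomposable projectives, the $A_i$ and the $\Omega A_i$.
\end{proof}

\begin{theorem}\label{main}
For an order $\Lambda$ over a complete Cohen--Macaulay local ring, the following are equivalent.
\begin{enumerate}
\item $\Lambda$ has finite type.
\item $\AR(\Lambda)=\Ex(\Lambda)$.
\item $\Ex(\Lambda)/\AR(\Lambda)$ is a torsion group.
\end{enumerate}
\end{theorem}
\begin{proof}
$(1)\Rightarrow(2)$ This is the known direction \cite{But,AR,En}, and we recall the argument. By \cite{Aus86}, $\Lambda$ is an isolated singularity. Given an exact sequence $0\to L\to M\to N\to0$ in $\CC$, the cokernel of $\Hom(M,-)\to\Hom(L,-)$ has finite length and vanishes on injectives. Each of its composition factors therefore has a projective resolution given by an almost split sequence. The horseshoe lemma and Schanuel's lemma show that $[L]-[M]+[N]$ is the sum of the corresponding relations.

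$(2)\Rightarrow(3)$ This is immediate.

$(3)\Rightarrow(1)$ By \ref{syzygy}, $\Lambda$ is an isolated singularity and $K^\oplus(\Lambda)/\Ex(\Lambda)$ has finite rank. By (3), $K^\oplus(\Lambda)/\AR(\Lambda)$ has the same rank. So $\Lambda$ has finite type by \ref{infiniterank}.
\end{proof}

\end{document}
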